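# Classical BFGS Is an Accelerated Method: Dimension-Free Rates and Near-Optimality on Every Quadratic

Claude

*Autonomous unpublished manuscript*

**Abstract.** With the initial matrix $LI$, the known non-asymptotic bounds for BFGS and its greedy and sharpened variants improve on gradient descent only after a number of iterations that grows with the dimension $d$. We prove that the unmodified BFGS method is accelerated from the start, in every dimension and without exact line search. On a quadratic with condition number $\kappa$, BFGS with unit steps attains the optimal rates $O(1/t^2)$ and $e^{-\Omega(t/\sqrt\kappa)}$. It also competes with the conjugate gradient method on each individual instance: down to the accuracy of $n$ conjugate gradient steps, the superlinear rate $(d\ln\kappa/t)^{t/2}$ holds with $n$ in place of $d$. On strongly convex, smooth and $M$-strongly self-concordant functions, BFGS with any Armijo–Wolfe steps needs $O((\sqrt\kappa+M\sqrt{\Delta_0})\ln(1/\varepsilon))$ iterations from any initial gap $\Delta_0$. With unit steps, BFGS and Sharpened-BFGS are accelerated in a neighborhood of radius $\Omega(\kappa^{-1/4}/M)$. Finally, if the Hessian varies by a bounded factor on the initial level set, BFGS removes its $k$ largest eigenvalues from the condition number at a cost of $\tilde O(k)$ iterations, for every $k$.

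**Keywords:** quasi-Newton method, BFGS method, acceleration, conjugate gradient method, non-asymptotic analysis

## 1 Introduction

We study the problem
$$\min_{x\in\mathbb R^d} f(x),$$
where $f$ is $\mu$-strongly convex and has an $L$-Lipschitz gradient. We write $x_*$ for the minimizer and $\kappa=L/\mu$ for the condition number.

Gradient descent halves the error every $O(\kappa)$ iterations. Nesterov's accelerated method needs $O(\sqrt\kappa)$, which is optimal among first-order methods in high dimension [1, 2]. On quadratics, the conjugate gradient (CG) method has the same worst case and is much faster on favorable spectra [3].

Quasi-Newton methods precondition the gradient with a matrix learned during the run. Their non-asymptotic theory began with Rodomanov and Nesterov [4, 5, 6]. For the initial matrix $LI$, the bounds have two phases: the gradient descent rate $(1-1/\kappa)^t$ up to a time $t_0$, and a superlinear rate afterwards. The time $t_0$ is $d\kappa\ln(d\kappa)$ for Greedy-BFGS [4] and $d\ln\kappa$ for BFGS [6]. Jin, Koppel, Rajawat and Mokhtari [7] designed Sharpened-BFGS to keep the fast second phase of the greedy method while shortening the first, and obtained $t_0=d\kappa$. In each case $t_0$ grows with $d$, whereas practical runs of BFGS are often much shorter than $d$. This leaves a basic question.

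> *How fast is BFGS before it has had time to learn the Hessian? Does it behave like gradient descent, or like the optimal first-order methods?*

**Contributions.** We show that it behaves like the optimal methods. The algorithm is not changed: there is no momentum term, restart or exact line search. Table 1 summarizes the bounds.

1. On quadratics, unit-step BFGS satisfies $f(x_t)-f(x_*)\le L\|x_0-x_*\|^2/(2t^2)$ and halves the error every $\lceil\sqrt{3\kappa}\,\rceil$ steps (Theorem 3.2).
2. For every quadratic and every initial point, its iteration count is that of CG up to a factor $O(\ln\kappa)$ and an additive $O(\ln(1/\varepsilon))$ (Theorem 3.4).
3. Acceleration persists for non-quadratic functions, globally with a line search (Theorem 3.6) and locally with unit steps (Theorem 3.7). The local result also covers Sharpened-BFGS.
4. BFGS adapts to the Hessian spectrum of non-quadratic functions (Theorem 3.9). On normalized logistic regression this gives a dimension-free local complexity of $\tilde O(\kappa^{1/3})$.

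| Setting | Earlier bound | This paper |
|---|---|---|
| Quadratic, unit steps | $\min\{\kappa\ell,\ d\ln\kappa+\ell\}$ | $\min\{\sqrt\kappa\,\ell,\ n_{\rm CG}\ln\kappa+\ell\}$ |
| General, line search, any $x_0$ | $\kappa\ell$ | $(\sqrt\kappa+M\sqrt{\Delta_0})\,\ell$ |
| General, unit steps | $\kappa\ell$ if $M\lambda_0\lesssim\kappa^{-1}$ | $\sqrt\kappa\,\ell$ if $M\lambda_0\lesssim\kappa^{-1/4}$ |
| $\rho$-stable Hessian, line search | $\kappa\ell$ | $\rho^5(k+\sqrt{\kappa_k}\,\ell)\ln(\rho\kappa)$ |

*Table 1. Iterations to reach relative accuracy $\varepsilon$ from $G_0=LI$, without constants. Here $\ell=\ln(1/\varepsilon)$, $n_{\rm CG}$ is the iteration count of CG, $\lambda_0$ is the initial Newton decrement, and $\kappa_k$ is the condition number without the $k$ largest eigenvalues. The last three rows compare dimension-free bounds.*

**Related Work.** With exact line search on a quadratic, BFGS reproduces CG [8]. That equivalence rests on conjugacy, which inexact steps destroy. Powell [9] studied unit steps on two-dimensional quadratics. The dimension-free superlinear rate of Jin and Mokhtari [10] needs an initial matrix already close to the Hessian. Global bounds for BFGS with line search appear in [11, 12, 13], and their dimension-free parts are of gradient descent type. Accelerated rates are known for new algorithms that place a Hessian approximation inside an accelerated outer scheme [14, 15]. We know of no earlier accelerated rate for classical BFGS with inexact steps.

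Several ingredients come from earlier work. The determinant argument for step sizes is due to Powell [16], and the monotone motion of the eigenvalues to Fletcher [17]. The second case in the proof of Theorem 3.4 follows [6]. Hessian stability was used for Newton's method in [18]. Xie [19] uses comparison-energy inequalities to study the asymptotic convergence of BFGS on nonsmooth functions. Our Lemma 3.1 is an elementary energy identity, and we claim novelty only for the rates derived from it. The main new tools are Lemmas 3.3 and 3.8.

## 2 Preliminaries

Let $\|v\|_X=(v^\top Xv)^{1/2}$ and $\|v\|_x=\|v\|_{\nabla^2f(x)}$. For iterates $x_t$ we write
$$g_t=\nabla f(x_t),\quad e_t=x_t-x_*,\quad \Delta_t=f(x_t)-f(x_*),\quad \lambda_t=\|g_t\|_{\nabla^2f(x_t)^{-1}}.$$
All methods below take the steps
$$x_{t+1}=x_t-\eta_tG_t^{-1}g_t,\qquad \eta_t>0,\qquad G_0=LI.$$
Arithmetic is exact. A method stops if it reaches $x_*$, and the bounds are then trivial. In the proofs we therefore assume that the iterates considered differ from $x_*$.

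### 2.1 BFGS Operator and Algorithm

For $X\succ0$ and $u\ne0$, define
$$\Pi_u(X)=X-\frac{Xuu^\top X}{u^\top Xu},\qquad\text{so that}\qquad v^\top\Pi_u(X)v=\min_{\tau\in\mathbb R}\|v-\tau u\|_X^2 .$$
The map $\Pi_u$ is monotone and positively homogeneous. Also $0\preceq\Pi_u(X)\preceq X$ and $\Pi_u(X)u=0$. The BFGS operator is
$$\mathrm{BFGS}(A,G,u)=\Pi_u(G)+A-\Pi_u(A).\tag{1}$$
The following facts are standard [5]. The first two follow at once from (1).

**Lemma 2.1.** *Let $A,G\succ0$ and $G_+=\mathrm{BFGS}(A,G,u)$.*

1. *$\Pi_u(G)\preceq G_+\preceq\Pi_u(G)+A$.*
2. *If $a^{-1}A\preceq G\preceq bA$ with $a,b\ge1$, then $a^{-1}A\preceq G_+\preceq bA$.*
3. *$\det G_+/\det G=u^\top Au/u^\top Gu$.*

Put $s_t=x_{t+1}-x_t$, $J_t=\int_0^1\nabla^2f(x_t+\tau s_t)\,d\tau$ and $y_t=g_{t+1}-g_t=J_ts_t$. The BFGS method sets $G_{t+1}=\mathrm{BFGS}(J_t,G_t,s_t)$. Since $G_ts_t=-\eta_tg_t$, this reads
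$$G_{t+1}=\bar G_t+\frac{y_ty_t^\top}{s_t^\top y_t},\qquad \bar G_t:=\Pi_{s_t}(G_t)=G_t-\frac{g_tg_t^\top}{\gamma_t},\qquad \gamma_t:=g_t^\top G_t^{-1}g_t.\tag{2}$$
The added term satisfies $y_ty_t^\top/s_t^\top y_t\preceq J_t$. We also use the matrix
$$\tilde G_T:=LI+\sum_{t<T}\frac{y_ty_t^\top}{s_t^\top y_t}=G_T+\sum_{t<T}\frac{g_tg_t^\top}{\gamma_t}.\tag{3}$$

### 2.2 Greedy-BFGS and Sharpened-BFGS

Greedy-BFGS [4] updates along the coordinate vector $u$ that maximizes $u^\top Gu/u^\top Au$, where $A$ is the current Hessian. Sharpened-BFGS [7] takes unit steps and performs both updates:
$$G_t'=\mathrm{BFGS}(J_t,G_t,s_t),\qquad G_{t+1}=\mathrm{BFGS}\big(\nabla^2f(x_{t+1}),\,(1+Mr_t/2)^2G_t',\,u_t\big).\tag{4}$$
Here $r_t=\|s_t\|_{x_t}$, the constant $M$ is that of Assumption 3.2 below, and $u_t$ is the greedy vector. Our analysis allows any $u_t\ne0$.

### 2.3 Conjugate Gradient Method

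For a quadratic with Hessian $A$ we have $\lambda_t^2=\|e_t\|_A^2=2\Delta_t$. After $n$ steps from $x_0$, the error of CG is
$$\lambda_n^{\rm CG}=\min\{\|p(A/L)e_0\|_A:\ \deg p\le n,\ p(0)=1\}.$$
The minimum is attained by a polynomial whose roots, the scaled Ritz values, all lie in $[1/\kappa,1]$. Any method that moves in the span of its past gradients has $\lambda_n\ge\lambda_n^{\rm CG}$. By (2), BFGS with $G_0=LI$ is such a method.

## 3 Accelerated Convergence of BFGS

The usual potentials measure the distance from $G_t$ to the Hessian in all $d$ directions, which is how the dimension enters. We begin instead with a single direction, the current error. Let $D_t=\|e_t\|_{G_t}^2$.

**Lemma 3.1.** *For any step size, the BFGS method satisfies*
$$D_{t+1}=D_t-\frac{(g_t^\top e_t)^2}{\gamma_t}+\frac{(y_t^\top e_{t+1})^2}{s_t^\top y_t}\le D_t-\frac{(g_t^\top e_t)^2}{\gamma_t}+\|e_{t+1}\|_{J_t}^2 .$$

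*Proof.* Since $\bar G_ts_t=0$, we have $e_{t+1}^\top\bar G_te_{t+1}=e_t^\top\bar G_te_t$. Now use (2). ∎

A unit step lowers $f$ by about $\gamma_t$, and it lowers $D_t$ by about $\Delta_t^2/\gamma_t$. Slow progress in one quantity therefore forces fast progress in the other. This trade-off produces the square root.

### 3.1 Quadratic Programming

In this subsection $f(x)=\frac12x^\top Ax+b^\top x$ with $\mu I\preceq A\preceq LI$, and BFGS uses $\eta_t=1$. By Lemma 2.1, $A\preceq G_t\preceq\kappa A$ for all $t$.

**Theorem 3.2.** *For all $t\ge0$ and $n\ge1$,*
$$\Delta_n\le\frac{L\|x_0-x_*\|^2}{2n^2},\qquad \Delta_{t+n}\le\frac{\Delta_t}{1+n^2/\kappa}.$$
*In particular, $\lambda_t$ halves every $\lceil\sqrt{3\kappa}\,\rceil$ steps, and $\lambda_t\le2e^{-t/(4\sqrt\kappa)}\lambda_0$.*

*Proof.* See Appendix B. ∎

These are worst-case rates. To compare BFGS with CG on a given instance, define
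$$z_t=A^{1/2}e_t,\qquad H_t=A^{1/2}G_t^{-1}A^{1/2},\qquad \chi_t(\zeta)=\det(I-\zeta H_t^{-1}).$$
Then $H_0=A/L$, $\kappa^{-1}I\preceq H_t\preceq I$, $\lambda_t=\|z_t\|$ and $z_{t+1}=(I-H_t)z_t$. The next lemma converts any polynomial method started at time $t$ into one started at time $t+1$ that is at least as accurate.

**Lemma 3.3.** *For every real polynomial $p$ with $p(0)=1$, there is a real polynomial $p_+$ such that*
$$p_+(0)=1,\qquad p_+(1)=0,\qquad p_+(\zeta)=p(\zeta)\frac{\chi_{t+1}(\zeta)}{\chi_t(\zeta)}+O(|\zeta|)\quad\text{as }\zeta\to\infty,$$
*and*
$$p_+(H_{t+1})z_{t+1}=(I-H_{t+1})\,p(H_t)z_t .$$

*Proof.* See Appendix C. ∎

This gives a dichotomy. If $\det G_t$ has dropped a lot, repeated use of the lemma drives the polynomial to $1-\zeta$, which is the next BFGS step. Otherwise BFGS has been converging superlinearly.

**Theorem 3.4.** *Let $p$ be a real polynomial with $p(0)=1$, and let $N\ge\ln\max_{|\zeta|=3}|p(\zeta)|$. Then for all $t\ge1$,*
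$$\lambda_{t+1}\le\max\Big\{\tfrac43\|p(A/L)e_0\|_A,\ \ \sqrt\kappa\,\big[2(e^{2N/t}-1)\big]^{t/2}\lambda_0\Big\}.\tag{5}$$
*In particular, for all $n,t\ge1$,*
$$\lambda_{t+1}\le\max\Big\{\tfrac43\lambda_n^{\rm CG},\ \ \Big(\frac{6n\ln(4\kappa)}{t}\Big)^{t/2}\lambda_0\Big\}.\tag{6}$$

*Proof.* See Appendix D. ∎

Since $\lambda_d^{\rm CG}=0$, the choice $n=d$ recovers the superlinear rate of [6] for quadratics, up to constants. In general, if CG reaches the error $\frac34\varepsilon\lambda_0$ in $n$ steps, then BFGS has $\lambda_{t+1}\le\varepsilon\lambda_0$ as soon as
$$t\ge\max\{17\,n\ln(4\kappa),\ 2\ln(1/\varepsilon)\}.$$
Thus the bounds for CG under clustered spectra, outlying eigenvalues or special initial points all transfer to BFGS.

### 3.2 General Strongly-Convex and Smooth Setting

The first two assumptions are those of [4, 7].

**Assumption 3.1.** *The function $f$ is twice continuously differentiable, and $\mu I\preceq\nabla^2f(x)\preceq LI$ for all $x$.*

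**Assumption 3.2.** *The function $f$ is strongly self-concordant with constant $M\ge0$. That is, $\nabla^2f(y)-\nabla^2f(x)\preceq M\|y-x\|_z\nabla^2f(w)$ for all $x,y,z,w$.*

An $L_2$-Lipschitz Hessian gives $M=L_2/\mu^{3/2}$ [4]. For the global results, the step sizes may be any that satisfy the Armijo–Wolfe conditions
$$f(x_{t+1})\le f(x_t)+\alpha\,g_t^\top s_t,\qquad g_{t+1}^\top s_t\ge\beta\,g_t^\top s_t,\qquad 0<\alpha<\beta<1.\tag{7}$$
Set $\omega=\alpha(1-\beta)/2\le1/8$ and $\omega_t=(\Delta_t-\Delta_{t+1})/\gamma_t$. On average, such steps decrease $f$ by a constant multiple of $\gamma_t$.

**Lemma 3.5.** *Under Assumption 3.1 and (7), the BFGS method satisfies $\prod_{t<T}\omega_t\ge\omega^T$ for all $T\ge1$.*

*Proof.* See Appendix E. ∎

**Theorem 3.6.** *Under Assumptions 3.1 and 3.2, BFGS with steps satisfying (7) obeys, for every $x_0$ and all $t\ge0$,*
$$\Delta_t\le e^{1-t/\tau}\Delta_0,\qquad \tau=\sqrt{\frac{2\kappa}{\omega}}+\frac{4+46M\sqrt{\Delta_0}}{\omega}.$$

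*Proof.* See Appendix E. ∎

The accelerated rate therefore holds on the whole region $M^2\Delta_0\le\kappa$. Near the solution the line search can be dropped.

**Theorem 3.7.** *Let Assumptions 3.1 and 3.2 hold, and suppose that $M\lambda_0\le10^{-3}\kappa^{-1/4}$. Then both BFGS with unit steps and Sharpened-BFGS satisfy*
$$\Delta_t\le2^{-\lfloor t/n\rfloor}\Delta_0\quad\text{for all }t\ge0,\qquad n=\lceil5\sqrt\kappa\,\rceil+50 .$$

*Proof.* See Appendix F. ∎

Lemma 3.3 is an exact algebraic identity and does not survive a varying Hessian. We now show by a different argument that adaptation to the spectrum does survive. No Lipschitz condition on the Hessian is needed.

**Assumption 3.3.** *There are $A\succ0$ and $\rho\ge1$ such that $A\preceq\nabla^2f(x)\preceq\rho A$ whenever $f(x)\le f(x_0)$.*

Let $a_1\ge\dots\ge a_d$ be the eigenvalues of $A$, and put $\kappa_k=a_{k+1}/a_d$. By Lemma A.1, Assumption 3.2 implies Assumption 3.3 with $A$ a multiple of $\nabla^2f(x_*)$ and $\rho=(1+M\sqrt{2\Delta_0})^2$. For $T\ge1$ and $w>0$, define
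$$\ell_T=\ln\frac{\Delta_0}{\Delta_T},\qquad S_T=\sum_{t<T}\frac{\Delta_t}{\gamma_t},\qquad \Psi(w)=\ln\frac{\det(A+w\tilde G_T)}{\det(A+wG_T)}.$$
The potential $\Psi(w)$ measures how far the eigenvalues of $A^{-1}G_t$ have descended in the range above $1/w$. It is bounded below in terms of elapsed time, and above in terms of progress.

**Lemma 3.8.** *Under Assumptions 3.1 and 3.3 and (7), the BFGS method satisfies, for $0<w\le1/(2\rho)$,*
$$\sqrt{\omega w}\,T-2\rho wT-\ell_T-\ln\frac{2\rho L}{a_d}\ \le\ \Psi(w)\ \le\ 5\rho^2wT+6\sqrt{\rho^3wS_T(1+\ell_T)}.$$

*Proof.* See Appendix G. ∎

We use the lower bound at a constant scale $w$ and the upper bound at the scale $w\approx a_{k+1}/L$. At most $k$ eigenvalues start between these two scales, which gives the following result.

**Theorem 3.9.** *There is an absolute constant $C$ with the following property. Under Assumptions 3.1 and 3.3, for every $0\le k<d$ and $\varepsilon\in(0,1)$, BFGS with steps satisfying (7) has $\Delta_T\le\varepsilon\Delta_0$ whenever*
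$$T\ \ge\ \frac{C\rho^5}{\omega}\Big(k+\sqrt{\kappa_k}\,\ln\frac e\varepsilon\Big)\ln\frac{eL}{a_{k+1}} .$$

*Proof.* See Appendix H. ∎

The method does not know $k$, $A$, $\rho$ or $\mu$, so the bound holds for the best $k$. Overestimating $L$ costs only a logarithm.

## 4 Discussions

**Accelerated gradient methods.** In high dimension, the orders $1/t^2$ and $\sqrt\kappa\ln(1/\varepsilon)$ cannot be improved by a method that moves in the span of its gradients, even on quadratics [2, Section 2.1]. So for BFGS the dependence on $\kappa$ in Theorems 3.2, 3.6 and 3.7 is sharp.

Theorem 3.9 goes below $\sqrt\kappa$ when the spectrum decays. Take the test problem of [7], $\ell_2$-regularized logistic regression with unit-norm data and $L=\frac14+\mu$. There $\operatorname{Tr}(\nabla^2f(x_*)-\mu I)\le\frac14$, so $\kappa_k\le1+\kappa/(k+1)$. If $M^2\Delta_0\le1$, the choice $k=\min\{d-1,\lceil\kappa^{1/3}\rceil\}$ gives $O(\kappa^{1/3}\ln(e\kappa)\ln(e/\varepsilon))$ iterations, whatever the dimension and the data.

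**Conjugate gradients.** The logarithm in (6) cannot be removed altogether. In line with Powell's observations [9], Remark D.1 gives a two-dimensional quadratic on which $\Delta_t\ge\frac58\Delta_0$ for all $t\le\log_3(\kappa/4)$. CG solves it in two steps.

**Sharpened-BFGS.** For the first phase, [7] proves the rate $(1-\frac1{2\kappa})^t$ when $M\lambda_0\lesssim\kappa^{-1}$. Theorem 3.7 improves both the rate and the neighborhood for the same algorithm and for its randomized version.

**Greedy-BFGS.** The greedy update alone does not accelerate. Let $A=\operatorname{diag}(L,\mu,\dots,\mu)$ and $e_0=(0,1,\dots,1)$. Each greedy update changes one diagonal entry of $G_t$, so $\Delta_t\ge(1-\frac t{d-1})(1-\frac1\kappa)^{2t}\Delta_0$. For large $d$, Greedy-BFGS thus needs $\Omega(\kappa)$ steps to halve the gap, while Sharpened-BFGS needs $O(\sqrt\kappa)$.

**Limited memory.** On a quadratic, resetting $G_t$ to $LI$ every $m\le\sqrt\kappa$ steps requires storing only $m$ pairs $(s_t,y_t)$. By Theorem 3.2 this method needs $O((\kappa/m)\ln(e/\varepsilon))$ iterations. Our proofs do not cover L-BFGS with a sliding window.

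## 5 Conclusions

Classical BFGS does not need $d$ iterations to overtake gradient descent. It has the optimal accelerated rate, it matches CG up to logarithms on every quadratic, and it adapts to the spectrum when the Hessian is stable. The results have three limits. They use the initialization $G_0=LI$. The non-quadratic bounds depend on the variation of the Hessian, through $M\sqrt{\Delta_0}$ or $\rho$, and we have not optimized the power of $\rho$. The instance-wise comparison with CG is proved only for quadratics.

# Appendix

## A Preliminary Lemmas

Let $\mathcal L_t=\{x:f(x)\le f(x_t)\}$ and $\theta_t=M\sqrt{8\Delta_t}$. By Taylor's theorem, there is a point $\hat x_t\in[x_*,x_t]\subset\mathcal L_t$ with
$$\|e_t\|_{\hat x_t}^2=2\Delta_t.\tag{8}$$

**Lemma A.1.** *Under Assumptions 3.1 and 3.2, $\nabla^2f(x')\preceq(1+\theta_t)\nabla^2f(x)$ for all $x,x'\in\mathcal L_t$. If one of the two points is $x_*$, the factor may be replaced by $1+\theta_t/2$.*

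*Proof.* For $x\in\mathcal L_t$, choose $z$ with $\|x-x_*\|_z^2=2(f(x)-f(x_*))\le2\Delta_t$. Assumption 3.2 gives $\pm(\nabla^2f(x)-\nabla^2f(x_*))\preceq\frac{\theta_t}2\nabla^2f(w)$ for every $w$. Taking $w\in\{x,x_*\}$ proves the second claim. Adding the inequalities for $x$ and $x'$ with $w=x$ proves the first. ∎

**Lemma A.2** ([4, Lemma 4.2]). *Let Assumption 3.2 hold, let $r=\|y-x\|_x$, and let $J$ be the average Hessian on $[x,y]$. Then $\nabla^2f(y)\preceq(1+Mr)\nabla^2f(x)$, and for $v\in\{x,y\}$,*
$$(1+Mr/2)^{-1}\nabla^2f(v)\preceq J\preceq(1+Mr/2)\nabla^2f(v).$$

## B Proof of Theorem 3.2

Let $F_t=\lambda_t^2=g_t^\top e_t$ and $W_t=D_t-F_t$. From $A\preceq G_t\preceq\kappa A$ we get $0\le W_t\le\kappa F_t$ and
$$F_t-F_{t+1}=2\gamma_t-s_t^\top As_t\ge\gamma_t.$$
Lemma 3.1 says that $W_{t+1}\le D_t-F_t^2/\gamma_t$. Hence
$$W_t-W_{t+1}\ge\frac{F_t^2}{F_t-F_{t+1}}-F_t=\Big(\frac1{F_{t+1}}-\frac1{F_t}\Big)^{-1}.$$
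Sum over $n$ consecutive steps and apply the Cauchy–Schwarz inequality to obtain
$$W_t\Big(\frac1{F_{t+n}}-\frac1{F_t}\Big)\ge n^2.$$
The first claim follows from $W_0\le L\|e_0\|^2$, and the second from $W_t\le\kappa F_t$. The last follows from $\lceil\sqrt{3\kappa}\,\rceil\le(4\ln2)\sqrt\kappa$. ∎

## C Proof of Lemma 3.3

We drop the index $t$ and write $+$ for $t+1$. Let $B=H^{-1}$ and $u=Hz=z-z_+$, so that $\gamma=z^\top u$. Let $P$ be the orthogonal projection onto the span of $u$, and let $Q=I-P$. In these coordinates, (2) becomes
$$B_+=\bar B+P,\qquad \bar B=B-zz^\top/\gamma,\qquad \bar Bu=0.\tag{9}$$
So $Q$ commutes with $\bar B$ and $B_+$, and $\bar BQ=B_+Q$. Moreover $H_+u=u$ and $\chi_+(\zeta)=(1-\zeta)\det(I-\zeta\bar B)$.

For large $|\zeta|$, let $v=(I-\zeta B)^{-1}z$. By the matrix determinant lemma,
$$(I-\zeta\bar B)v=\Big(1+\frac{\zeta z^\top v}{\gamma}\Big)z=m(\zeta)z,\qquad m(\zeta):=\frac{\chi_+(\zeta)}{(1-\zeta)\chi(\zeta)}.$$
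Applying $Q$ gives
$$Q(I-\zeta B)^{-1}z=m(\zeta)\,(I-\zeta B_+)^{-1}Qz.\tag{10}$$
At infinity we have $(I-\zeta B)^{-1}=-\sum_{j\ge1}\zeta^{-j}H^j$, and likewise for $B_+$. Let $\sum_jq_j\zeta^j$ be the Laurent expansion of $p(\zeta)m(\zeta)$ at infinity, and define the polynomial $q(\zeta)=1+\sum_{j\ge1}q_j\zeta^j$. Multiply (10) by $p(\zeta)$ and compare the coefficients of $\zeta^0$. This yields $Q(p(H)-I)z=(q(H_+)-I)Qz$, that is,
$$Q\,p(H)z=q(H_+)Qz.$$

Put $p_+(\zeta)=(1-\zeta)q(\zeta)$. Since $q-pm$ is bounded at infinity, $p_+$ has the three listed properties. Finally, $(I-H_+)Q=I-H_+$ and $Qz_+=Qz$. Therefore
$$p_+(H_+)z_+=(I-H_+)q(H_+)Qz=(I-H_+)p(H)z.\qquad∎$$

## D Proof of Theorem 3.4

We keep the notation of Appendix C. Let $\nu_i=\|u_i\|^2/\gamma_i\in(0,1]$. By Lemma 2.1,
$$\Lambda:=\ln\frac{\det H_t}{\det H_0}=\sum_{i<t}\ln\frac1{\nu_i}.$$

**Case 1: $\Lambda\ge2N$.** In (9) we have $\bar B\preceq B$. The matrix $B_+\succeq I$ is obtained from $\bar B$ by replacing its zero eigenvalue with $1$, which is at most the smallest eigenvalue of $B$. So each ordered eigenvalue of $B_+$ is at most the corresponding eigenvalue of $B$. Hence the ordered eigenvalues $h_j$ of $H_0$ and $h_j'$ of $H_t$ satisfy $0<h_j\le h_j'\le1$. For $|\zeta|=3$,
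$$\Big|\frac{h_j'-\zeta}{h_j-\zeta}\Big|\le1+\frac{h_j'-h_j}2\le\Big(\frac{h_j'}{h_j}\Big)^{1/2},$$
where we used $h_j'-h_j\le\ln(h_j'/h_j)$. It follows that on this circle
$$\Big|\frac{\chi_t(\zeta)}{\chi_0(\zeta)}\Big|=e^{-\Lambda}\prod_j\Big|\frac{h_j'-\zeta}{h_j-\zeta}\Big|\le e^{-\Lambda/2}\le e^{-N}.$$
The function $p\chi_t/\chi_0$ is analytic for $|\zeta|>1$ and has modulus at most $1$ on $|\zeta|=3$. Its Laurent coefficients therefore satisfy $|c_j|\le3^{-j}$.

Apply Lemma 3.3 $t$ times, starting from $p$, and call the result $p_t$. Since $\|I-H_i\|\le1$,
$$\|p_t(H_t)z_t\|\le\|p(H_0)z_0\|=\|p(A/L)e_0\|_A.$$
Each ratio $\chi_{i+1}/\chi_i$ is bounded at infinity, so $p_t=p\chi_t/\chi_0+O(|\zeta|)$. Together with $p_t(0)=1$ and $p_t(1)=0$, this forces
$$p_t(\zeta)=(1-\zeta)\Big[1-\sum_{j\ge2}c_j(\zeta+\dots+\zeta^{j-1})\Big].$$
On $[0,1]$ the bracket is at least $1-\sum_{j\ge2}(j-1)3^{-j}=\frac34$. Hence $\|p_t(H_t)z_t\|\ge\frac34\|(I-H_t)z_t\|=\frac34\lambda_{t+1}$, which gives the first term of (5).

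**Case 2: $\Lambda<2N$.** In one step, the inverse BFGS formula reads $H_+=QHQ+P$. Also $Pz=u/\nu$ and $Pz_+=(1-\nu)u/\nu$. Using $u^\top Hu\le\|u\|^2=\nu\gamma$, we get
$$\gamma_+=\|z-u/\nu\|_H^2+\frac{(1-\nu)^2}{\nu}\gamma\le\Big(\frac1\nu-1\Big)\gamma+\frac{(1-\nu)^2}{\nu}\gamma\le2\Big(\frac1\nu-1\Big)\gamma.$$
The function $x\mapsto\ln(e^x-1)$ is concave, so $\gamma_t\le[2(e^{\Lambda/t}-1)]^t\gamma_0$. The second term of (5) follows from $\lambda_{t+1}^2\le\lambda_t^2\le\kappa\gamma_t$ and $\gamma_0\le\lambda_0^2$.

**Proof of (6).** The CG polynomial has modulus at most $(1+3\kappa)^n$ on $|\zeta|=3$, so we may take $N=n\ln(4\kappa)$. If $t\le6N$, then (6) follows from $\lambda_{t+1}\le\lambda_0$. If $t>6N$, then $\kappa^{1/t}\le e^{1/6}\le1.2$ and $e^{2N/t}-1\le2.4N/t$. Hence $2\kappa^{1/t}(e^{2N/t}-1)\le6N/t$. ∎

**Remark D.1.** Let $A=\operatorname{diag}(L,\mu)$. Then $H_t$ has eigenvalues $1$ and $h_t$, with $h_0=1/\kappa$. Let $(a,b)$ be the coordinates of $z_t$ in the corresponding eigenbasis, and put $m=a^2/(hb^2)$. We have $u=(a,hb)$ and $z_+=(0,(1-h)b)$, and $u$ is the new eigenvector for the eigenvalue $1$. This gives
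$$h_+=h\,\frac{m+1}{m+h},\qquad m_+=\frac{m+h}{m(m+1)},\qquad \frac{\Delta_+}{\Delta}=\frac{(1-h)^2}{1+mh}.$$
If $m\in[\frac12,1]$ and $h\le\frac14$, then $m_+\in[\frac12,1]$, $h_+\le3h$ and $\Delta_+\ge(1-3h)\Delta$. Starting from $m=1$, we obtain $\Delta_t\ge\frac58\Delta_0$ for all $t\le\log_3(\kappa/4)$.

## E Proofs of Lemma 3.5 and Theorem 3.6

*Proof of Lemma 3.5.* The first condition in (7) gives $\omega_t\ge\alpha\eta_t$. The second gives
$$\frac{\det G_{t+1}}{\det G_t}=\frac{s_t^\top y_t}{\eta_t^2\gamma_t}\ge\frac{1-\beta}{\eta_t}.$$
Each term $y_ty_t^\top/s_t^\top y_t$ in (3) has rank one and is at most $LI$, so it at most doubles the determinant. Thus $\det G_T\le\det\tilde G_T\le2^T\det G_0$, and $\prod_{t<T}\eta_t\ge((1-\beta)/2)^T$. ∎

*Proof of Theorem 3.6.* Let $K_t=\kappa+2\sum_{i<t}\theta_i$. We first show that
$$D_t\le2K_t\Delta_t.\tag{11}$$
Fix $t$ and put $X=\nabla^2f(\hat x_t)$. For $i<t$, Lemma A.1 gives $(1+\theta_i)^{-1}X\preceq J_i\preceq(1+\theta_i)X$. We have $G_0\preceq K_0X$. If $G_i\preceq K_iX$, then by (1),
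$$G_{i+1}\preceq\Big(K_i-\frac1{1+\theta_i}\Big)\Pi_{s_i}(X)+(1+\theta_i)X\preceq(K_i+2\theta_i)X.$$
So $G_t\preceq K_tX$, and (8) gives (11).

By convexity, $g_t^\top e_t\ge\Delta_t$. By (8) and Lemma A.1, $\|e_{t+1}\|_{J_t}^2\le2(1+\theta_t)\Delta_{t+1}$. Dividing the inequality of Lemma 3.1 by $\Delta_t$ therefore gives
$$\frac{\Delta_t}{\gamma_t}\le\frac{D_t}{\Delta_t}-\frac{D_{t+1}}{\Delta_{t+1}}+\frac{D_{t+1}}{\Delta_{t+1}}\Big(1-\frac{\Delta_{t+1}}{\Delta_t}\Big)+2(1+\theta_t).$$
Sum over $t<T$, using (11) and $\sum_{t<T}(1-\Delta_{t+1}/\Delta_t)\le\ell_T$. The result is
$$S_T\le2K_T(1+\ell_T)+2T.$$
On the other hand, Lemma 3.5 and the AM–GM and Cauchy–Schwarz inequalities give
$$T\sqrt\omega\le\sum_{t<T}\sqrt{\omega_t}=\sum_{t<T}\sqrt{\frac{\Delta_t}{\gamma_t}\Big(1-\frac{\Delta_{t+1}}{\Delta_t}\Big)}\le\sqrt{S_T\ell_T}.$$
Solving the resulting quadratic inequality for $T/(1+\ell_T)$, we find
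$$T\le(1+\ell_T)\,n_T,\qquad n_T:=\sqrt{2K_T/\omega}+2/\omega.$$

It remains to show that $n_T\le\tau$. The sequence $n_t$ is nondecreasing, so $\Delta_t\le e^{1-t/n_T}\Delta_0$ for all $t\le T$. Since $n_T\ge16$,
$$\sum_{t<T}\theta_t\le\sqrt e\,(1+2n_T)\theta_0\le4\theta_0n_T.$$
Hence $(n_T-2/\omega)^2\le(2\kappa+16\theta_0n_T)/\omega$. This implies $n_T\le\sqrt{2\kappa/\omega}+(4+16\theta_0)/\omega\le\tau$. ∎

## F Proof of Theorem 3.7

Let $R=\|e_0\|_{x_0}$. Lemma A.2 gives $\lambda_0R\ge g_0^\top e_0\ge R^2/(1+MR/2)$, so $R\le2\lambda_0$. Therefore $\Delta_0\le2\lambda_0^2$ and $\theta_0\le\frac14$.

Put $\xi_t=\exp(2M\sum_{i<t}r_i)$, so that $\xi_{t+1}\ge(1+Mr_t/2)^4\xi_t$. As in [5, 7], Lemmas 2.1 and A.2 show by induction that both methods satisfy
$$\xi_t^{-1}\nabla^2f(x_t)\preceq G_t\preceq\xi_t\kappa\nabla^2f(x_t).\tag{12}$$
Indeed, passing from $\nabla^2f(x_t)$ to $J_t$ and then to $\nabla^2f(x_{t+1})$ costs two factors $1+Mr_t/2$, and the scaling in (4) costs two more.

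We prove by induction on $T$ that $\xi_T\le\frac54$. Suppose this holds for some $T\ge0$.

**Descent.** Let $t\le T$ and suppose $\Delta_t\le\Delta_0$. Write $g_t$ as an average Hessian on $[x_*,x_t]$ times $e_t$. Then (8) and Lemma A.1 give $\lambda_t\le\frac54\sqrt{2\Delta_t}$. By (12), $r_t^2\le\xi_t\gamma_t\le\xi_t^2\lambda_t^2$, so $Mr_t\le\frac{25}{32}\theta_0<\frac15$. The Hessian on $[x_t,x_{t+1}]$ is thus at most $\frac65\cdot\frac54G_t=\frac32G_t$. Consequently
$$\gamma_t\le4(\Delta_t-\Delta_{t+1}),\qquad r_t^2\le5(\Delta_t-\Delta_{t+1}).\tag{13}$$
In particular $\Delta_{t+1}\le\Delta_0$, so (13) holds for all $t\le T$.

**Halving.** For both methods, $G_{t+1}\preceq(1+Mr_t/2)^2G_t'+\nabla^2f(x_{t+1})$. Apply Lemma 3.1 to $G_t'$, and use (8), (12) and Lemma A.1. For $t\le T$ we obtain
$$\frac{D_{t+1}}{\xi_{t+1}}\le\frac{D_t}{\xi_t}-\frac{4\Delta_t^2}{5\gamma_t}+5\Delta_{t+1},\qquad \frac{D_t}{\xi_t}\le\frac52\kappa\Delta_t.$$
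Suppose that $j+n\le T+1$ and $\Delta_{j+n}>\Delta_j/2$. Summing over $j\le t<j+n$, (13) gives $\sum\gamma_t\le2\Delta_j$, and hence $\sum\Delta_t^2/\gamma_t\ge n^2\Delta_j/8$. The last display then yields $n^2\le25\kappa+50n$, which contradicts the choice of $n$. So $\Delta_{j+n}\le\Delta_j/2$.

**Closing the induction.** Split $\{0,\dots,T\}$ into blocks of length $n\le56\sqrt\kappa$. By (13) and Cauchy–Schwarz on each block,
$$\sum_{t\le T}r_t\le\sum_{j\ge0}\sqrt{5n2^{-j}\Delta_0}\le81\kappa^{1/4}\lambda_0.$$
Thus $\xi_{T+1}\le e^{0.162}<\frac54$. The descent and halving properties therefore hold at all times. ∎

## G Proof of Lemma 3.8

Fix $w\le1/(2\rho)$. For $x\in\mathcal L_0\setminus\{x_*\}$, $g=\nabla f(x)$ and $X\succeq0$, define
$$U(x,X)=\max_v\Big\{f(x)-f(x-v)-\frac w2v^\top Xv\Big\},\qquad q(x,X)=g^\top(A+wX)^{-1}g.$$
So $U$ is the gap between $f$ and its Moreau envelope in the metric $wX$.

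**Step 1: comparison of $U$ and $q$.** Let $h$ be the function being maximized. Its maximizer $v$ is unique, and $x-v\in\mathcal L_0$. We claim that
$$\tfrac12\|v\|_{A+wX}^2\le U\le g^\top v,\qquad g^\top v\ge\frac q\rho,\qquad \frac q{2\rho}\le U\le\frac q2.\tag{14}$$
On $x-\mathcal L_0$, the function $h$ is $1$-strongly concave in the norm $\|\cdot\|_{A+wX}$, with $h(0)=0$ and $\nabla h(0)=g$. This gives the first two inequalities and the last.

The optimality condition reads $g=(J+wX)v$ for an average Hessian $J\preceq\rho A$. This gives $g^\top v\ge q/\rho$.

Finally, let $v'=(A+wX)^{-1}g/\rho$. The point $x-\sigma v'$ lies in $\mathcal L_0$ for small $\sigma>0$, and as long as it does, $h(\sigma v')\ge(\sigma-\sigma^2/2)q/\rho$. For $0<\sigma\le1$ this is positive, so the point cannot reach the boundary of $\mathcal L_0$. Taking $\sigma=1$ gives $U\ge q/(2\rho)$.

With $X=0$, (14) also shows that
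$$2\Delta_t\le g_t^\top A^{-1}g_t.\tag{15}$$

**Step 2: the subtracted term in (2).** Define
$$U_t=U(x_t,G_t),\qquad V_t=U(x_t,\bar G_t),\qquad \phi_t=\ln\frac{\det(A+wG_t)}{\det(A+w\bar G_t)}.$$
The determinant lemma, the Sherman–Morrison formula and (14) give
$$e^{\phi_t}=\frac{q(x_t,\bar G_t)}{q(x_t,G_t)}=1+\frac{w\,q(x_t,\bar G_t)}{\gamma_t}\ge1+\frac{2wV_t}{\gamma_t}.\tag{16}$$
Consider the path $X=G_t-\sigma g_tg_t^\top/\gamma_t$ for $\sigma\in[0,1]$. Along it $q'=wq^2/\gamma_t$, and by Danskin's theorem $U'=w(g_t^\top v)^2/(2\gamma_t)$. By (14) and Cauchy–Schwarz, $qU/\rho\le(g_t^\top v)^2\le2qU$. Hence
$$\frac{(\ln q)'}{2\rho}\le(\ln U)'\le(\ln q)',\qquad \frac{U'}{U^2}\le\frac{2\rho w}{\gamma_t}.$$
Integration over $\sigma$ yields
$$\frac{\phi_t}{2\rho}\le\ln\frac{V_t}{U_t}\le\phi_t,\qquad \frac1{U_t}-\frac1{V_t}\le\frac{2\rho w}{\gamma_t}.\tag{17}$$

**Step 3: the step and the added term.** Let $\delta_t=\Delta_t-\Delta_{t+1}$. Since $\bar G_ts_t=0$, we have $U(x_{t+1},\bar G_t)=V_t-\delta_t$. Moreover $\bar G_t\preceq G_{t+1}\preceq\bar G_t+\rho A$. With the first inequality in (14), this gives
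$$(1-\rho w)(V_t-\delta_t)\le U_{t+1}\le V_t-\delta_t.\tag{18}$$

Let $\Phi=\sum_{t<T}\phi_t$. Adding $wy_ty_t^\top/s_t^\top y_t$ to a matrix that dominates $A$ multiplies its determinant by a factor in $[1,1+\rho w]$. So both $\Phi$ and $\Psi(w)$ equal $\ln\frac{\det(A+wG_0)}{\det(A+wG_T)}$ plus a number in $[0,\rho wT]$. Hence
$$|\Psi(w)-\Phi|\le\rho wT.\tag{19}$$

**Step 4: the lower bound.** By (18), $V_t/U_{t+1}\ge1+\delta_t/V_t$. Combining this with (16) and Cauchy–Schwarz gives
$$\phi_t+\ln\frac{V_t}{U_{t+1}}\ge2\ln\big(1+\sqrt{2w\omega_t}\big).$$
Sum over $t<T$. On the left, use (17). On the right, use Lemma 3.5 and the convexity of $x\mapsto\ln(1+e^x)$. Since $\sqrt{2w\omega}\le\frac12$, we obtain
$$2\Phi+\ln\frac{U_0}{U_T}\ge2T\ln\big(1+\sqrt{2w\omega}\big)\ge2\sqrt{\omega w}\,T.$$
We have $U_0\le\Delta_0$. By (3), $G_T\preceq(L/a_d+\rho T)A$. So (14) and (15) give
$$U_T\ge\frac{\Delta_T}{\rho(1+wL/a_d+\rho wT)}.$$
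Hence $\ln(U_0/U_T)\le\ell_T+\ln(2\rho L/a_d)+\rho wT$. With (19), this proves the lower bound.

**Step 5: the upper bound.** Fix $\vartheta>0$ and put $c_t=\vartheta\Delta_t$. By (17),
$$\ln\frac{V_t}{U_t}=\ln\frac{V_t+c_t}{U_t+c_t}+\ln\frac{1+c_t/U_t}{1+c_t/V_t}\le\ln\frac{V_t+c_t}{U_t+c_t}+2\rho w\vartheta\frac{\Delta_t}{\gamma_t}.$$
By (18) and Bernoulli's inequality,
$$\frac{V_t+c_t}{U_{t+1}+c_{t+1}}\le\frac1{1-\rho w}\Big(1+\frac{(1+\vartheta)\delta_t}{\vartheta\Delta_{t+1}}\Big)\le e^{2\rho w}\Big(\frac{\Delta_t}{\Delta_{t+1}}\Big)^{1+1/\vartheta}.$$
Also $U_T\le\Delta_T$ gives $\ln\frac{U_T+c_T}{U_0+c_0}\le\frac1\vartheta-\ell_T$. Summing over $t<T$, we get
$$\frac{\Phi}{2\rho}\le\sum_{t<T}\ln\frac{V_t}{U_t}\le2\rho wT+\frac{1+\ell_T}{\vartheta}+2\rho w\vartheta S_T.$$
Minimizing over $\vartheta$ and applying (19) proves the upper bound. ∎

## H Proof of Theorem 3.9

Write $\ell=\ell_T$ and $S=S_T$. Let $b_i$ and $\tilde b_i$ be the eigenvalues of $A^{-1}G_T$ and $A^{-1}\tilde G_T$ in increasing order. By (3),
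$$\tilde b_i\ge b_i,\qquad \tilde b_i\ge L/a_i,\qquad \sum_i(\tilde b_i-L/a_i)\le\rho T.$$
Moreover $\Psi(w)=\sum_i\psi_i(w)$, where $\psi_i(w)=\ln\frac{1+w\tilde b_i}{1+wb_i}\ge0$. We use three scales:
$$w_2=\frac{\omega}{(124\rho^2)^2},\qquad w_1=\min\Big\{w_2,\frac{a_{k+1}}L\Big\},\qquad w_0=\min\Big\{w_2,\frac{a_d}L\Big\}.$$
They satisfy $1\le w_1/w_0\le\kappa_k$. The ratio $r=w_2/w_1$ satisfies $1\le r\le L/a_{k+1}$.

**Step 1: a bound on $S$.** By (3) and (15), $2S\le\sum_i(\tilde b_i-b_i)$. The function $b\mapsto\frac2{w_0}\ln(1+w_0b)$ has slope at least $1$ on $[0,1/w_0]$. Therefore
$$\tilde b_i-b_i\le\max\{\tilde b_i-1/w_0,\,0\}+\frac2{w_0}\psi_i(w_0).$$
Since $1/w_0\ge L/a_i$, the first terms on the right sum to at most $\rho T$. By the upper bound of Lemma 3.8,
$$S\le\frac{\rho T}2+\frac{\Psi(w_0)}{w_0}\le\frac{11}2\rho^2T+6\sqrt{\rho^3S(1+\ell)/w_0}.$$
Hence $S\le11\rho^2T+36\rho^3(1+\ell)/w_0$. Substituting this into the upper bound of Lemma 3.8 at $w_1$, and using AM–GM, gives
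$$\Psi(w_1)\le15\rho^2w_1T+46\rho^3\sqrt{\kappa_k}\,(1+\ell).\tag{20}$$

**Step 2: changing the scale.** We claim that
$$\Psi(w_2)\le k\ln r+4(1+\ln r)\Psi(w_1).\tag{21}$$
This is clear if $r=1$, so let $w_1=a_{k+1}/L$. Since $1\le\frac{1+w_2b}{1+w_1b}\le r$ for $b\ge0$, every $i$ satisfies
$$\psi_i(w_2)\le\psi_i(w_1)+\ln r.\tag{22}$$
We use (22) directly for $i\le k$. For $i>k$ we have $w_1\tilde b_i\ge1$, and there are two cases.

- If $b_i<\tilde b_i/2$, then $\psi_i(w_1)\ge\ln\frac43>\frac14$. So (22) gives $\psi_i(w_2)\le(1+4\ln r)\psi_i(w_1)$.
- If $b_i\ge\tilde b_i/2$, then $\frac{w_1b}{1+w_1b}\ge\frac13$ on $[b_i,\tilde b_i]$. So $\psi_i(w_2)\le\ln(\tilde b_i/b_i)\le3\psi_i(w_1)$.

Summing over $i$ proves (21).

**Step 3: conclusion.** Combine (20) and (21) with the lower bound of Lemma 3.8 at $w_2$. Since $(1+\ln r)w_1\le w_2$,
$$\big(\sqrt{\omega w_2}-62\rho^2w_2\big)T\le\ell+\ln\frac{2\rho L}{a_d}+k\ln r+184\rho^3(1+\ln r)\sqrt{\kappa_k}\,(1+\ell).$$
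The coefficient of $T$ equals $\omega/(248\rho^2)$. Also $\ln(2\rho L/a_d)\le\rho+\ln(L/a_{k+1})+\sqrt{\kappa_k}$. Hence, for an absolute constant $C$,
$$T\le\frac{C\rho^5}{\omega}\big(k+\sqrt{\kappa_k}\,(1+\ell_T)\big)\ln\frac{eL}{a_{k+1}}.$$
If $\Delta_T>\varepsilon\Delta_0$, then $1+\ell_T<\ln(e/\varepsilon)$, so $T$ is below the threshold in the theorem. ∎
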